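\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\DT}{\Delta\mathbf{T}}
\newcommand{\OO}{\mathcal{O}_2}
\newcommand{\lB}{\mathbb{B}}
\newcommand{\lK}{\mathbb{K}}
\newcommand{\lC}{\mathbb{C}}
\newcommand{\lF}{\mathbb{F}}
\newcommand{\lN}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Boundary rigidity and injective envelopes]{Boundary rigidity and nuclear subalgebras\\ of injective envelopes}
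\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a reduced free product $A$ is rigid in its Bass--Serre algebra $\DT(A,\varphi)$ exactly when both states are GNS-essential, and that $\DT(A,\varphi)$ then lies in the injective envelope $I(A)$.
Next we drop the free product structure: if $A$ is any unital separable exact prime antiliminal $\Cs$-algebra, then a generic unital embedding into the Cuntz algebra satisfies $A\subset\OO\subset I(A)$.
We prove Ozawa's conjecture on nuclear subalgebras of injective envelopes for all separable exact $\Cs$-algebras that are prime or antiliminal, and we show that it fails without separability.
\end{abstract}
\maketitle

\section{Introduction}

Kirchberg's embedding theorem \cite{KP} places every separable exact $\Cs$-algebra $A$ inside the nuclear $\Cs$-algebra $\OO$.
This paper asks how tightly a nuclear algebra can be made to fit around $A$.
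An inclusion $A\subset B$ is \emph{rigid} if the only completely positive map $B\to B$ that fixes $A$ pointwise is the identity.
A stronger requirement is that $B$ be a $\Cs$-subalgebra of Hamana's injective envelope $I(A)$ \cite{Hamana}.

Ozawa \cite{Ozawa} showed that $\Cs_{\rm r}(\lF_n)\subset C(\partial\lF_n)\rtimes\lF_n\subset I(\Cs_{\rm r}(\lF_n))$. He conjectured that every separable exact $A$ admits a nuclear $N$ with $A\subset N\subset I(A)$.
The conjecture was proved for reduced $\Cs$-algebras of exact groups by Kalantar and Kennedy \cite{KK}, and for reduced crossed products of commutative algebras by exact groups by Buss, Echterhoff and Willett \cite[Corollary 8.4]{BEW}.
Suzuki \cite{Suzuki} constructed rigid embeddings of certain crossed products by $\lF_\infty$ into Kirchberg algebras.

The work closest to ours is due to Hasegawa.
To a reduced free product $(A,\varphi)=(A_1,\varphi_1)\star(A_2,\varphi_2)$ he attached a $\Cs$-algebra $\DT(A,\varphi)\supset A$, modelled on the compactified Bass--Serre tree, which is nuclear when $A_1$ and $A_2$ are \cite{Hasegawa-BS}.
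Call a state \emph{GNS-essential} if the range of its GNS representation meets the compact operators only in $0$.
The main theorem of \cite{Hasegawa} says that $A\subset\DT(A,\varphi)$ is rigid if both states are GNS-essential and $\varphi_1$ has an additional approximation property.
Our first result removes the additional hypothesis, strengthens the conclusion, and supplies the converse.

\begin{theorem}\label{thm-free}
Let $(A,\varphi)=(A_1,\varphi_1)\star(A_2,\varphi_2)$, where $A_i\neq\lC$ is unital and $\varphi_i$ has a faithful GNS representation. The following are equivalent:
\begin{itemize}
\item[(i)] $\varphi_1$ and $\varphi_2$ are GNS-essential;
\item[(ii)] $A\subset\DT(A,\varphi)\subset I(A)$;
\item[(iii)] $A\subset\DT(A,\varphi)$ is rigid.
\end{itemize}
\end{theorem}

Under (i), this proves Ozawa's conjecture for $A$ when the free factors are nuclear.
It turns out that no group or tree is needed to produce such embeddings.
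Recall that a $\Cs$-algebra is \emph{antiliminal} if it has no non-zero type I ideal, or equivalently no non-zero commutative hereditary subalgebra.

\begin{theorem}\label{thm-O2}
A unital $\Cs$-algebra $A$ satisfies $A\subset\OO\subset I(A)$ for some copy of $\OO$ if and only if $A$ is separable, exact, prime and antiliminal.
In that case the unital embeddings $A\to\OO$ with this property form a comeagre set in the point-norm topology. These embeddings are rigid, and $I(A)\cong I(\OO)$.
\end{theorem}

The theorem applies to every infinite-dimensional simple unital separable exact $\Cs$-algebra. For instance, $\Cs_{\rm r}(\lF_2)$ and the CAR algebra have isomorphic injective envelopes.
It also applies to reduced free products of separable \emph{exact} algebras with respect to GNS-essential states (Remark \ref{rem-free}).
Working over a base space, and treating ideals of compact operators by $KK$-theory, we obtain the following.

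\begin{theorem}\label{thm-Ozawa}
Let $A$ be a separable exact $\Cs$-algebra that does not contain infinitely many mutually orthogonal non-zero type I ideals.
Then there is a separable nuclear $\Cs$-algebra $N$ with $A\subset N\subset I(A)$.
In particular, Ozawa's conjecture holds for every separable exact $\Cs$-algebra that is simple, prime or antiliminal.
\end{theorem}

The conjecture is stated without separability in \cite[Conjecture 1.2]{KK} and in \cite{BEW}. In that form it is false, even for prime algebras.

\begin{theorem}\label{thm-counter}
There is a unital exact $\Cs$-algebra $A$ with $\lK(\ell^2)\subset A\subset\lB(\ell^2)=I(A)$ such that no $\Cs$-algebra between $A$ and $I(A)$ is nuclear.
\end{theorem}

We do not settle the separable conjecture in full.
Our results reduce it to algebras with an essential type I ideal of infinite spectrum. That case would imply a weak form of the AF embedding problem (Remark \ref{rem-left}).

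The key step towards Theorems \ref{thm-O2} and \ref{thm-Ozawa} is Lemma \ref{lem-key}. It moves an element of $A$ under any prescribed positive element of $\OO$ by a unitary that almost commutes with a given finite subset of $A$.
Combining excision with almost central unitaries is in the spirit of the homogeneity theorem for pure states \cite{KOS}. Here the unitary comes from Kirchberg's uniqueness theorem.

\section{Preliminaries}

Inclusions of unital $\Cs$-algebras are unital, ideals are closed and two-sided, and ucp means unital completely positive.
We write $A^n$ for the columns $M_{n,1}(A)$, and $\cQ(H)$ for the Calkin algebra.
We refer to \cite{BO} for multiplicative domains, for Voiculescu's theorem, and for the fact that exactness passes to subalgebras, quotients and semisplit extensions.

The injective envelope of a unital $\Cs$-algebra $A$ is an injective $\Cs$-algebra $I(A)\supset A$ such that every ucp map on $I(A)$ that is completely isometric on $A$ is completely isometric.
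This property determines $I(A)$, and the inclusion $A\subset I(A)$ is rigid \cite{Hamana}.
For non-unital $A$ one passes to the unitization.
We call an inclusion $A\subset B$ \emph{essential} if every ucp map from $B$ to a $\Cs$-algebra that restricts to an injective $*$-homomorphism on $A$ is completely isometric.
The next lemma is standard.

\begin{lemma}\label{lem-ess}
An inclusion $A\subset B$ is essential if and only if $A\subset I(A)$ extends to an injective $*$-homomorphism $B\to I(A)$.
In that case $A\subset B$ is rigid and $I(B)=I(A)$.
\end{lemma}
\begin{proof}
Suppose that $A\subset B\subset I(A)$. Any ucp map from $B$ to $\lB(H)$ or to $I(A)$ extends to $I(A)$. Hence $A\subset B$ is essential and rigid. Also $I(A)$ has the defining property of $I(B)$.

Conversely, let $A\subset B$ be essential, with $B\subset\lB(H)$.
Extend $A\subset I(A)$ to a ucp map $\Phi\colon B\to I(A)$, which is then completely isometric. Extend $\Phi^{-1}$ to a ucp map $\Psi\colon I(A)\to\lB(H)$.
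Since $\Psi$ is completely isometric on $A$, it is injective. By the Schwarz inequality,
\[
b^*b\le\Psi(\Phi(b)^*\Phi(b))\le\Psi(\Phi(b^*b))=b^*b .
\]
Thus $\Phi(b)^*\Phi(b)=\Phi(b^*b)$ for all $b$, and $\Phi$ is a $*$-homomorphism.
\end{proof}

It follows that a composition of essential inclusions is essential. A finite direct sum of essential inclusions is also essential, because the units of the summands lie in the multiplicative domain of any ucp map under consideration.

\begin{lemma}\label{lem-crit}
Let $A\subset B$. Suppose that for every $n$, every $\ve>0$, and every $b$ in a dense subset of the positive norm-one elements of $M_n(B)$, there is $c\in A^n$ with
\begin{equation}\label{eq-crit}
\|(1-b)c\|<\ve\|c\|.
\end{equation}
Then $A\subset B$ is essential. This is the case if $A$ contains an essential ideal of $B$.
\end{lemma}
\begin{proof}
Let $\Phi$ be a ucp map on $B$ that is an injective $*$-homomorphism on $A$. We use the same letter for its matrix amplifications.
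As $A$ is in the multiplicative domain, \eqref{eq-crit} gives $\|(1-\Phi(b))\Phi(c)\|<\ve\|\Phi(c)\|$, so $\|\Phi(b)\|>1-\ve$.
Hence $\Phi$ preserves the norm of every positive matrix over $B$.
For a matrix $x$ of norm one, apply this to $\left(\begin{smallmatrix}1&x\\x^*&1\end{smallmatrix}\right)$. We get $1+\|\Phi(x)\|=2$, so $\Phi$ is completely isometric.

If $J\subset A$ is an essential ideal of $B$, take for $c$ any non-zero element of $(b-1+\ve/2)_+J^n$.
\end{proof}

In particular, $I(A)=\lB(H)$ whenever $\lK(H)\subset A\subset\lB(H)$.

\begin{lemma}\label{lem-prime}
Let $A\subset B$ be essential, with $A$ separable and $B$ simple and infinite-dimensional. Then $A$ is prime and antiliminal.
\end{lemma}
\begin{proof}
Let $B\subset\lB(H)$, and let $J_1,J_2$ be orthogonal ideals of $A$. Let $p$ be the projection onto $\overline{J_1H}$.
The ucp map $b\mapsto pbp+p^\perp bp^\perp$ fixes $A$ and kills $J_1BJ_2$. Hence $J_1BJ_2=0$, and one of $J_1,J_2$ is zero.
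So $A$ is prime.
If $A$ were not antiliminal, it would have an essential ideal $\lK(H')$. Then $\lK(H')\subset B\subset I(A)=\lB(H')$, which is impossible since $B$ is simple, unital and infinite-dimensional.
\end{proof}

We use three theorems of Kirchberg. Let $\OO^\omega$ be the norm ultrapower of $\OO$ along a free ultrafilter $\omega$ on $\lN$.

\begin{theorem}\label{thm-K}
Let $E$ be a unital separable exact $\Cs$-algebra.
\begin{itemize}
\item[(a)] If $E$ is a continuous field with non-zero fibres over a compact metrizable space $X$, then there is a unital $C(X)$-linear embedding $E\to C(X,\OO)$. In particular, $E$ always embeds unitally in $\OO$.
\item[(b)] Any two unital injective nuclear $*$-homomorphisms from $E$ to $\OO$ are approximately unitarily equivalent. The same holds with $\OO^\omega$ in place of $\OO$.
\item[(c)] If $D$ is a unital Kirchberg algebra, then every element of $KK(E,D)$ that sends $[1_E]$ to $[1_D]$ is the class of a unital embedding.
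\end{itemize}
\end{theorem}

Part (a) is Kirchberg's appendix to \cite{Blanchard}, and (c) is contained in \cite[Theorem A]{Gabe2}.
Part (b) is a case of the uniqueness theorem for nuclear $\OO$-stable maps \cite[\S3]{Gabe1}; see also \cite{KP} and \cite[Theorem B]{Gabe2}.
That theorem applies because both targets are simple and every separable subalgebra of $\OO^\omega$ commutes with a unital copy of $\OO$.

\section{Free products}

Let $(A,\varphi)$ be as in Theorem \ref{thm-free}, acting on its GNS space $\cH$ with cyclic vector $\xi$.
Indices are taken modulo $2$. Put $A_i^\circ=\ker\varphi_i$ and $\cH_i=\overline{A_i\xi}$.
Let $P$ be the projection onto the closed span of the vectors $w\xi$, where $w$ is a reduced word beginning in $A_2^\circ$. Let $p_\xi$ be the projection onto $\lC\xi$.

We recall from \cite[\S\S2--3]{Hasegawa} that $\DT=\DT(A,\varphi)$ is generated by $A$ and projections $e_1$ and $e_2=1-e_1$ satisfying
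\begin{equation}\label{eq-rel}
e_iae_i=\varphi(a)e_i\qquad(a\in A_i).
\end{equation}
It has representations $\sigma_1,\sigma_2$ on $\cH$, both extending that of $A$, such that $\sigma_1\oplus\sigma_2$ is faithful and
\[
\sigma_1(e_1)=P,\qquad \sigma_2(e_1)=P+p_\xi .
\]
If both states are GNS-essential, then $\DT$ is simple and purely infinite \cite[Theorem 3.5]{Hasegawa}.

The induction on word length in the next proof follows \cite[Lemma 4.2]{Hasegawa}. The difference is that we start it from a state adapted to the given map.

\begin{proposition}\label{prop-compress}
Assume that $A_1$ is infinite-dimensional. Let $\Phi\colon\DT\to\lB(H)$ be a ucp map that is an injective $*$-homomorphism on $A$.
Then there are a Hilbert space $\cL\ne0$ and a ucp map $\Psi\colon\lB(H)\to\lB(\cL)$ such that $\Psi\circ\Phi$ is a $*$-homomorphism.
\end{proposition}
\begin{proof}
Identify $A$ with $\Phi(A)$, and put $x_i=\Phi(e_i)$.
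Choose a sequence $(h_k)$ of mutually orthogonal positive norm-one elements of $A_1$. It tends to $0$ strongly on $\cH$.
Choose states $\psi_k$ on $\lB(H)$ with $\psi_k(h_k)=1$, so that $\psi_k=\psi_k(h_k\,\cdot\,h_k)$.
For $a\in A_1$, \eqref{eq-rel} gives
\[
\psi_k(a^*x_1a)=\psi_k(\Phi(h_ka^*e_1ah_k))\le\|e_1ah_k^2a^*e_1\|=\|h_ka^*\xi\|^2\longrightarrow0 .
\]
Let $\pi$ be the GNS representation of a weak$^*$ cluster point of $(\psi_k)$, with cyclic vector $\zeta$. Put $\cL_i=\ker\pi(x_i)$.
We have shown that $\pi(A_1)\zeta\subset\cL_1$.

For $a\in A_i^\circ$ we have $e_ia=e_iae_{i+1}$, hence $a^*e_ia\le\|a\|^2e_{i+1}$. Applying $\Phi$ gives $a^*x_ia\le\|a\|^2x_{i+1}$, and therefore
$\pi(A_i^\circ)\cL_{i+1}\subset\cL_i$.
By induction, $\pi(wa)\zeta\in\cL_1\cup\cL_2$ whenever $a\in A_1$ and $w$ is either $1$ or a reduced word ending in $A_2^\circ$.
These vectors span a dense subspace of $\cL=\overline{\pi(A)\zeta}$.
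Since $x_1+x_2=1$, each of them is either killed or fixed by $\pi(x_1)$.
So $\pi(x_1)$ leaves $\cL$ invariant and restricts to a projection on it.

Let $\Psi$ be the compression of $\pi$ to $\cL$. The multiplicative domain of $\Psi\circ\Phi$ contains $A$ and $e_1$, hence is all of $\DT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-free}]
(i)$\Rightarrow$(ii). Here $A_1$ is infinite-dimensional and $\DT$ is simple. So the $*$-homomorphism $\Psi\circ\Phi$ of Proposition \ref{prop-compress} is injective, which forces $\Phi$ to be completely isometric. Now apply Lemma \ref{lem-ess}.
The same lemma gives (ii)$\Rightarrow$(iii).

(iii)$\Rightarrow$(i). Suppose that (i) fails. By symmetry we may assume that some non-zero $a\in A_1$ is compact on $\cH_1$.
In the usual identification $\cH\cong\cH_1\otimes(P+p_\xi)\cH$, the algebra $A_1$ acts on the first factor, and $\sigma_2(e_1)$ is the rank-one projection onto $\lC\xi$ tensored with $1$.
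By \eqref{eq-rel}, the closed span of $A_1e_1A_1$ is a $\Cs$-algebra, and $\sigma_2$ maps it onto $\lK(\cH_1)\otimes1$.
It therefore contains an element $k$ with $\sigma_2(k)=\sigma_2(a)$.
On the other hand, $\sigma_1(k)$ vanishes on $\cH_1$, because $P$ does. So $a-k$ is a non-zero element of $J=\ker\sigma_2$.

The difference $\sigma_2(x)-\sigma_1(x)$ is compact for every $x\in\DT$, since this holds on the generators. Thus $\sigma_1$ embeds $J$ in $\lK(\cH)$.
Choose a minimal non-zero ideal $J_0$ of $J$, and a subspace $\cH_0$ on which $\sigma_1(J_0)$ acts irreducibly and non-trivially.
The projection $q$ onto $\cH_0$ commutes with $\sigma_1(\DT)$, and $\rho=\sigma_1|_{\cH_0}$ maps $J_0$ isomorphically onto $\lK(\cH_0)$.
Define $\delta(x)\in J_0$ and $\Phi(x)\in\DT$ by
\[
\rho(\delta(x))=q(\sigma_2(x)-\sigma_1(x))q,\qquad\Phi(x)=x+\delta(x).
\]
The injective $*$-homomorphism $y\mapsto(\rho(y),y+J_0)$ sends $\Phi(x)$ to $(q\sigma_2(x)q,\,x+J_0)$. Hence $\Phi$ is ucp, and it fixes $A$.
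Since $q\neq0$ commutes with $A$ and $\xi$ is cyclic, we have $q\xi\neq0$. Therefore $\rho(\delta(e_1))=qp_\xi q\ne0$, and the inclusion is not rigid.
\end{proof}

\section{Approximation of embeddings}

We now show that an embedding into $\OO$ can be perturbed so as to satisfy any single instance of \eqref{eq-crit}. Unitaries act on columns by conjugating each entry.

\begin{lemma}\label{lem-key}
Let $A\subset\OO$ have a faithful irreducible representation $\sigma$ on $H$ with $\sigma(A)\cap\lK(H)=0$.
Let $b\in M_n(\OO)$ be positive of norm one, let $F\subset A$ be finite, and let $\ve>0$.
Then there are a unitary $u\in\OO$ and $c\in A^n$ such that
\[
\|uau^*-a\|<\ve\quad(a\in F),\qquad\|(1-b)ucu^*\|<\ve\|c\| .
\]
\end{lemma}
\begin{proof}
Put $E=\sigma(A)+\lK(H)$, and fix a unit vector $\zeta\in H$. We construct two embeddings of $E$, one adapted to $b$ and one adapted to $A$, and then compare them.

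\emph{The first embedding.}
A state of $M_n(\OO)$ with value $1$ at $b$ yields a unital representation $\pi$ of $\OO$ on a separable Hilbert space, and a unit vector $\eta=(\eta_1,\dots,\eta_n)$ with $\pi(b)\eta=\eta$.
The representation $\pi$ is faithful, and its range contains no non-zero compact operator.
By Voiculescu's theorem we may assume that $\pi$ acts on $H$, that $\pi(a)-\sigma(a)$ is compact for $a\in A$, and that it has norm less than $\ve/2$ for $a\in F$.
Then $E$ is contained in the nuclear algebra $\pi(\OO)+\lK(H)$. In particular $E$ is exact.
Let $v\in\lK(H)^n$ be the column with entries $\langle\,\cdot\,,\zeta\rangle\eta_i$. Then $\|v\|=1$ and $\pi(b)v=v$.

Take a unital embedding $j\colon\pi(\OO)+\lK(H)\to\OO$.
By Theorem \ref{thm-K}(b), after conjugating $j$ we have $\|j\pi(b)-b\|<\ve$, and $\|j\pi(a)-a\|<\ve/2$ for $a\in F$.
The restriction $\alpha=j|_E$ is nuclear and satisfies
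\begin{equation}\label{eq-alpha}
\|\alpha(\sigma(a))-a\|<\ve\quad(a\in F),\qquad\|(1-b)\alpha(v)\|<\ve .
\end{equation}

\emph{The second embedding.}
The state $\phi=\langle\sigma(\cdot)\zeta,\zeta\rangle$ of $A$ is pure.
By excision \cite{AAP}, there are positive norm-one elements $h_k\in A$ with $\|h_kah_k-\phi(a)h_k^2\|\to0$ for all $a\in A$.
Put $g_k=k(h_k-1+1/k)_+\in A$, which has norm one.
Since $\OO$ has real rank zero, the hereditary subalgebra $\overline{g_k\OO g_k}$ has an approximate unit of projections \cite{BP}. So it contains a projection $q_k$ with $\|q_kg_k-g_k\|<1/k$. Necessarily $\|(1-h_k)q_k\|\le1/k$.
The elements $q=(q_k)$ and $g=(g_k)$ of $\OO^\omega$ therefore satisfy
\begin{equation}\label{eq-q}
qaq=\phi(a)q\quad(a\in A),\qquad qg=g,\qquad\|g\|=1 .
\end{equation}

By Kadison's transitivity theorem, $\sigma(A)\zeta=H$.
By \eqref{eq-q}, the formula $t(\sigma(a)\zeta)=aq$ defines a linear map $t\colon H\to\OO^\omega$ with
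\[
t(\mu)^*t(\nu)=\langle\nu,\mu\rangle q,\qquad at(\mu)=t(\sigma(a)\mu).
\]
As $\sigma(A)\cap\lK(H)=0$, we obtain a unital $*$-homomorphism $\beta\colon E\to\OO^\omega$ such that
\[
\beta(\sigma(a))=a,\qquad\beta(\langle\,\cdot\,,\nu\rangle\mu)=t(\mu)t(\nu)^* .
\]
It is non-zero on the simple essential ideal $\lK(H)$, hence injective.

We check that $\beta$ is nuclear. Let $(r_m)$ be an approximate unit of $\lK(H)$ that is quasicentral for $E$. For $x\in\sigma(a)+\lK(H)$ we have
\[
\beta(x)=\lim_m\Bigl(\beta(r_m^{1/2}xr_m^{1/2})+\beta(1-r_m)^{1/2}\,a\,\beta(1-r_m)^{1/2}\Bigr).
\]
As functions of $x$, both summands are completely positive. The first factors through $\lK(H)$ and the second through $\OO$, so both are nuclear.

\emph{Comparison.}
Choose $z\in A^n$ with $\sigma(z_i)\zeta=\eta_i$. Then $\beta(v)=zq$ and $\phi(z^*z)=1$.
By \eqref{eq-q}, we have $zg=\beta(v)g$ and $\|zg\|^2=\|gqz^*zqg\|=1$.
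By Theorem \ref{thm-K}(b), $\alpha$ and $\beta$ are approximately unitarily equivalent in $\OO^\omega$. So \eqref{eq-alpha} gives a unitary $w\in\OO^\omega$ with
\[
\|waw^*-a\|<\ve\quad(a\in F),\qquad\|(1-b)w\beta(v)w^*\|<\ve .
\]
Multiplying the last element on the right by $wgw^*$, we get $\|(1-b)w(zg)w^*\|<\ve\|zg\|$.
Lift $w$ to a sequence of unitaries $(u_k)$. For $\omega$-almost all $k$, the pair $u=u_k$, $c=zg_k$ has the required properties.
\end{proof}

For algebras that are not prime we need a base space over which to apply Lemma \ref{lem-key}.

\begin{lemma}\label{lem-base}
Let $A$ be unital, separable and antiliminal.
There are a totally disconnected compact metrizable space $X$, a dense subset $X_0$, and proper ideals $J_x$ of $A$ for $x\in X$, with the following properties.
\begin{itemize}
\item[(i)] For each $a\in A$, the function $x\mapsto\|a+J_x\|$ is continuous and has supremum $\|a\|$.
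\item[(ii)] For $x\in X_0$, the algebra $A/J_x$ has a faithful irreducible representation whose range contains no non-zero compact operator.
\item[(iii)] If $x\in X_0$ and $V$ is a clopen neighbourhood of $x$, then some ideal $L$ satisfies $L\not\subset J_x$ and $L\subset J_y$ for all $y\notin V$.
\end{itemize}
If $A$ is prime, then $X$ can be taken to be a point.
\end{lemma}
\begin{proof}
The space $\Prim A$ is a Baire space, and the functions $\nu_a(J)=\|a+J\|$ on it are lower semicontinuous \cite[Chapter 4]{Pedersen}.
Let $(U_k)$ enumerate the open sets $\{\nu_a>t\}$, where $t$ is rational and $a$ runs through a countable dense subset $A_0$ of $A$.
Each boundary $\partial U_k$ is nowhere dense.

For $h\in A_+$, let $C_h$ be the set of $J\in\Prim A$ such that $h\notin J$ and $hAh$ is commutative modulo $J$. This is the intersection of an open set and a closed set.
If $C_h$ contained the spectrum of a non-zero ideal $L$, then $\overline{hLh}$ would be a non-zero commutative hereditary subalgebra of $A$.
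So $C_h$ has empty interior, and being locally closed it is nowhere dense.

Suppose that the range of an irreducible representation $\sigma$ contains a non-zero compact operator. Then it contains a rank-one projection $p$.
In a fixed countable dense subset of $A_+$ there is $a$ with $\|\sigma(a)-p\|<1/2$. For $h=(a-1/2)_+$ the operator $\sigma(h)$ has rank one, so $\ker\sigma\in C_h$.
Thus the kernels of such representations form a meagre set.
Let $Y\subset\Prim A$ be the complement of the union of this set and all the $\partial U_k$. Then $Y$ is dense.

The map $\chi=(1_{U_k})_k\colon Y\to\{0,1\}^{\lN}$ is continuous. Put $X_0=\chi(Y)$, and let $X$ be its closure.
For $a\in A_0$, the function $\nu_a$ is within $1/m$ of the finite sum $m^{-1}\sum_{l\ge1}1_{\{\nu_a>l/m\}}$.
Hence $\nu_a|_Y=\hat\nu_a\circ\chi$ for a unique $\hat\nu_a\in C(X)$. By uniform approximation the same holds for all $a\in A$.
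For each $x\in X$, the map $a\mapsto\hat\nu_a(x)$ is a $\Cs$-seminorm with value $1$ at the unit. Let $J_x$ be its kernel.
Then $J_{\chi(J)}=J$ for $J\in Y$, and (i) and (ii) follow.

For (iii), write $\chi^{-1}(V)=U\cap Y$ with $U$ open in $\Prim A$, and let $L$ be the ideal with spectrum $U$.
Then $L\not\subset J_x$, and $L\subset J_y$ for $y\in X_0\setminus V$.
Since $X_0\setminus V$ is dense in $X\setminus V$, (i) extends this inclusion to all $y\notin V$.

Finally, if $A$ is prime, then every non-empty $U_k$ is dense and therefore contains $Y$. So $\chi$ is constant.
\end{proof}

\begin{theorem}\label{thm-generic}
Let $A$ be unital, separable, exact and antiliminal, and take $X$ and $(J_x)$ as in Lemma \ref{lem-base}.
Let $\cE$ be the set of unital $*$-homomorphisms $\iota\colon A\to C(X,\OO)$ whose evaluations $\iota_x$ satisfy $\ker\iota_x=J_x$ for all $x$.
Then $\cE$ is non-empty and completely metrizable in the point-norm topology. The inclusion $\iota(A)\subset C(X,\OO)$ is essential for comeagre many $\iota\in\cE$.
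\end{theorem}
\begin{proof}
The set $\cE$ is defined by the closed conditions $\|\iota_x(a)\|=\|a+J_x\|$. So it is completely metrizable, and its members are injective.
The subalgebra of $\prod_xA/J_x$ generated by $A$ and $C(X)$ is a continuous field with fibres $A/J_x$. It is exact, being a quotient of $C(X)\otimes A$.
A $C(X)$-linear embedding is injective on each fibre, so Theorem \ref{thm-K}(a) shows that $\cE\ne\emptyset$.

For a positive norm-one $b\in M_n(C(X,\OO))$ and $0<\ve<1$, put
\[
\cE(b,\ve)=\{\iota\in\cE:\|(1-b)\iota(c)\|<\ve\|c\|\text{ for some }c\in A^n\}.
\]
This set is open. By Lemma \ref{lem-crit}, separability and the Baire category theorem, it suffices to prove that it is dense.

Fix $\iota\in\cE$, a finite set $F\subset A$, and $0<\delta<\ve/4$.
Choose $x\in X_0$ with $\|b(x)\|>1-\ve/4$.
Apply Lemma \ref{lem-key} to $\iota_x(A)$ and $b(x)/\|b(x)\|$. We get a unitary $u\in\OO$ and $c\in A^n$ with $\|\iota_x(c)\|=1$ such that
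\[
\|u\iota_y(a)u^*-\iota_y(a)\|<\delta\quad(a\in F),\qquad\|(1-b(y))u\iota_y(c)u^*\|<\ve/2
\]
hold for $y=x$. By continuity they hold for all $y$ in a clopen neighbourhood $V$ of $x$.
Define $\iota'\in\cE$ by $\iota'_y=u\iota_y(\cdot)u^*$ for $y\in V$, and $\iota'_y=\iota_y$ for $y\notin V$. Then $\iota'$ is within $\delta$ of $\iota$ on $F$.

Take $L$ as in Lemma \ref{lem-base}(iii). Since $\iota_x(A)$ is prime, $\iota_x(L)$ is an essential ideal of it. So some contraction $l\in L$ satisfies $\|\iota_x(cl)\|>1/2$.
The function $\iota'(cl)$ vanishes outside $V$, and therefore
\[
\|(1-b)\iota'(cl)\|\le\ve/2<\ve\|cl\| .
\]
Thus $\iota'\in\cE(b,\ve)$.
\end{proof}

\section{Proofs of Theorems \ref{thm-O2} and \ref{thm-Ozawa}}

\begin{proof}[Proof of Theorem \ref{thm-O2}]
If $A\subset\OO\subset I(A)$, then $A$ is separable and exact, and it is prime and antiliminal by Lemma \ref{lem-prime}.
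Conversely, if $A$ has these four properties, apply Theorem \ref{thm-generic} with $X$ a point. Then $\cE$ is the set of all unital embeddings $A\to\OO$, and Lemma \ref{lem-ess} gives all the assertions.
\end{proof}

\begin{remark}\label{rem-free}
Let $A_1$ and $A_2$ be separable and exact, with GNS-essential states. Their reduced free product $A$ is exact \cite{Dykema}. It is prime and antiliminal by Theorem \ref{thm-free} and Lemma \ref{lem-prime}.
Hence $A\subset\OO\subset I(A)$, although $\DT(A,\varphi)$ need not be nuclear.
\end{remark}

It remains to deal with ideals of compact operators.

\begin{proposition}\label{prop-typeI}
Let $\lK(H)\subset A\subset\lB(H)$ with $A$ unital, separable and exact. Then some separable nuclear $\Cs$-algebra lies between $A$ and $\lB(H)$.
\end{proposition}
\begin{proof}
The space $H$ is separable, and we may assume that it is infinite-dimensional.
Put $C=A/\lK(H)$, which is exact, and let $\tau\colon C\to\cQ(H)$ be the inclusion.
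Since $A$ is exact, it is locally reflexive \cite[Chapter 9]{BO}. As $\lK(H)$ is nuclear, the quotient map $A\to C$ has a ucp section by the Effros--Haagerup lifting theorem \cite{EH}.
So $\tau$ defines a class $[\tau]\in\Ext(C)^{-1}\cong KK^1(C,\lC)$; see \cite[\S\S15--17]{Blackadar}.

Let $D$ be a unital Kirchberg algebra satisfying the UCT, with $K_0(D)=0$ and $K_1(D)=\mathbb Z$.
It is $KK$-equivalent to $C_0(\mathbb R)$, so there is an invertible element $y\in KK^1(D,\lC)$.
Represent $y$ by an injective $*$-homomorphism $\tau_D\colon D\to\cQ(H)$. Cutting down by a projection that lifts $\tau_D(1)$, we may take $\tau_D$ unital.
Because $K_0(D)=0$, Theorem \ref{thm-K}(c) gives a unital embedding $j\colon C\to D$ with $[j]\otimes_Dy=[\tau]$.

Thus $\tau_D\circ j$ and $\tau$ become unitarily equivalent after adding split extensions.
Cutting down by the images of the unit, we may assume that these split extensions are unital and that the equivalence is implemented by a unitary of the Calkin algebra.
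By Voiculescu's theorem, the unital injective extensions $\tau_D\circ j$ and $\tau$ absorb unital split extensions.
Hence $\tau=w(\tau_D\circ j)(\cdot)w^*$ for a unitary $w\in\cQ(H)$.
The preimage of $w\tau_D(D)w^*$ in $\lB(H)$ contains $A$. It is an extension of $D$ by $\lK(H)$, so it is separable and nuclear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Ozawa}]
A non-unital algebra is an essential ideal of its unitization, so the hypothesis passes to the unitization. We may thus assume that $A$ is unital.
The largest type I ideal of $A$ has an essential ideal $J$ with Hausdorff spectrum \cite[\S6.2]{Pedersen}.
An infinite Hausdorff space contains infinitely many disjoint non-empty open sets. So by hypothesis the spectrum is finite, and $J=\bigoplus_{i=1}^m\lK(H_i)$ for some $m\ge0$.
Let $\pi_i\colon A\to\lB(H_i)$ be the corresponding representations.

Write ${}^\perp$ for annihilators, and put $L=J^\perp=\bigcap_i\ker\pi_i$.
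This ideal has zero intersection with the largest type I ideal, so it is antiliminal.
The quotient $A'=A/L^\perp$ contains $L$ as an essential ideal, so it is antiliminal too. We omit it if it is zero.
The natural map
\[
A\longrightarrow A'\oplus\pi_1(A)\oplus\dots\oplus\pi_m(A)
\]
is injective, and its range contains the essential ideal $L\oplus J$ of the target. By Lemma \ref{lem-crit} it is an essential inclusion.

Theorem \ref{thm-generic} gives an essential inclusion $A'\subset C(X,\OO)$.
Proposition \ref{prop-typeI} gives separable nuclear algebras $N_i$ with $\pi_i(A)\subset N_i\subset\lB(H_i)$, and $\pi_i(A)\subset N_i$ is essential by Lemma \ref{lem-crit}.
Therefore $A\subset N=C(X,\OO)\oplus N_1\oplus\dots\oplus N_m$ is essential, and Lemma \ref{lem-ess} completes the proof.
\end{proof}

\begin{remark}\label{rem-left}
For an arbitrary separable exact $A$, the same argument reduces the conjecture for $A$ to the conjecture for $A/L$, which has an essential type I ideal.
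When that ideal has infinite spectrum, a different problem appears.

Let $C$ be unital, separable, exact and quasidiagonal. Then $C$ embeds in some $\prod_nM_{k(n)}/\bigoplus_nM_{k(n)}$ with a ucp lift.
Its preimage $A$ is exact, and $I(A)=\prod_nM_{k(n)}$ by Lemma \ref{lem-crit}.
If a separable nuclear $N$ lies between them, then $N/\bigoplus_nM_{k(n)}$ is nuclear and contains $C$. It is quasidiagonal by the Choi--Effros lifting theorem.
So the full conjecture implies that every separable exact quasidiagonal $\Cs$-algebra embeds in a nuclear quasidiagonal one.
This is a weak form of the AF embedding problem \cite[Problem 1.1]{Schafhauser}, and we know of no proof of it.
\end{remark}

\section{Proof of Theorem \ref{thm-counter}}

Let $D=\Cs_{\rm r}(\lF_2)$ act on $H_0=\ell^2(\lF_2)$. It is simple and exact, it is not nuclear, and it contains no non-zero compact operator.
Let $D$ act diagonally on $H=\bigoplus_{n\ge1}H_n$, where each $H_n$ is a copy of $H_0$.
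For $T\in\lB(H)$, let $T_n\in\lB(H_0)$ be its compression to $H_n$, and put
\[
d_n(T)=\dist(T_n,D+\lK(H_0)).
\]
Let $\mathcal G$ be the family of finite sets $G$ of self-adjoint operators on $H$ with $\inf_n\max_{T\in G}d_n(T)>0$.

\begin{lemma}\label{lem-G}
Every nuclear $\Cs$-algebra $N$ with $D\subset N\subset\lB(H)$ contains some $G\in\mathcal G$.
\end{lemma}
\begin{proof}
Otherwise there is a net of indices $(n_\lambda)$ with $d_{n_\lambda}(T)\to0$ for all $T\in N$.
Regard $D$ as a subalgebra of $\cQ(H_0)$. The ucp maps $N\to\cQ(H_0)$ given by $T\mapsto T_{n_\lambda}+\lK(H_0)$ fix $D$.
A point-weak$^*$ cluster point of these maps takes values in $D^{**}\subset\cQ(H_0)^{**}$.
By \cite[Proposition 3.6.6]{BO}, $D\otimes_{\max}C\subset N\otimes_{\max}C$ for every $\Cs$-algebra $C$. So $D$ is nuclear, a contradiction.
\end{proof}

\begin{lemma}\label{lem-kill}
Let $T\in\lB(H)$ be self-adjoint, and let $S\subset\lN$ be infinite with $\inf_{n\in S}d_n(T)>0$.
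Then there are a state $\phi$ on $D$ and matrix units $(w_{ij})_{i,j=1}^4$ in $\lB(H)$ such that:
\begin{itemize}
\item[(i)] each $w_{ij}$ is a direct sum of finite-rank operators on the spaces $H_n$ with $n\in S$;
\item[(ii)] $w_{ij}dw_{kl}-\delta_{jk}\phi(d)w_{il}$ is compact for all $d\in D$;
\item[(iii)] the $\Cs$-algebra generated by $T$, the $w_{ij}$ and $\lK(H)$ is not exact.
\end{itemize}
\end{lemma}
\begin{proof}
For $n\in S$, the Hahn--Banach theorem gives a hermitian functional of norm one on $\cQ(H_0)$ that vanishes on $D$ and has value $d_n(T)$ at the image of $T_n$.
Its Jordan decomposition yields states $f_n,g_n$ on $\lB(H_0)$ that vanish on $\lK(H_0)$, agree on $D$, and satisfy $f_n(T_n)-g_n(T_n)=2d_n(T)$.
Shrinking $S$, we may assume that along $S$ we have $f_n|_D\to\phi$ pointwise, $f_n(T_n)\to s$ and $g_n(T_n)\to t$, where $s\ne t$.

The full group algebra $\Cs(\lF_2)$ is residually finite-dimensional and not exact \cite[\S7.4 and \S3.7]{BO}. It is generated by the unit and four positive contractions.
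So there are positive contractions $q_{n,i}\in M_{r(n)}$, for $n\in S$ and $1\le i\le4$, such that the operators $q_i=\bigoplus_nq_{n,i}$ and $1$ generate a copy of $\Cs(\lF_2)$.
Define ucp maps $\Lambda_n\colon\lB(H_0)\to M_{4r(n)}$ by
\[
\Lambda_n(y)=\bigoplus_{i=1}^4\bigl(f_n(y)q_{n,i}+g_n(y)(1-q_{n,i})\bigr).
\]
They vanish on $\lK(H_0)$.

The matrix form of Glimm's lemma \cite[\S1.7]{BO} gives an isometry $v_n\colon\lC^{4r(n)}\to H_n$ with $\|v_n^*yv_n-\Lambda_n(y)\|<1/n$ for $y=T_n$ and for the first $n$ terms $y$ of a fixed dense sequence in $D$.
Its range can be taken orthogonal to any given finite-dimensional subspace, because $\Lambda_n$ kills the projection onto that subspace.
Choosing the $v_n$ successively, we arrange that $v_n^*Tv_m=0$ for $m<n$. Since $T$ is self-adjoint, this then holds for all $m\neq n$.

Let $V_i\colon\bigoplus_{n\in S}\lC^{r(n)}\to H$ be the direct sum of the restrictions of the $v_n$ to the $i$-th copy of $\lC^{r(n)}$.
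The $V_i$ are isometries with orthogonal ranges, and the operators
\[
V_i^*dV_j-\delta_{ij}\phi(d)1\quad(d\in D),\qquad V_i^*TV_i-t1-(s-t)q_i
\]
are compact. So $w_{ij}=V_iV_j^*$ satisfy (i) and (ii).
The operator $w_{1i}Tw_{i1}-tw_{11}$ is a compact perturbation of $(s-t)V_1q_iV_1^*$. Hence the algebra in (iii) contains $w_{11}$ and all the $V_1q_iV_1^*$, and these generate a copy of $\Cs(\lF_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-counter}]
The family $\mathcal G$ has cardinality at most $2^{\aleph_0}$. So we can choose infinite sets $S_G\subset\lN$, for $G\in\mathcal G$, any two of which have finite intersection.
Shrinking $S_G$, we find $T_G\in G$ with $\inf_{n\in S_G}d_n(T_G)>0$.
Let $w^G_{ij}$ be the matrix units given by Lemma \ref{lem-kill} for $T_G$ and $S_G$.
Let $A$ be the $\Cs$-algebra generated by $D$, $\lK(H)$ and all the $w^G_{ij}$. Then $I(A)=\lB(H)$.

We show that $A$ is exact. Let $I_G\subset\cQ(H)$ be the image of the closed span of the operators $dw^G_{ij}d'$, where $d,d'\in D$ and $1\le i,j\le 4$.
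By Lemma \ref{lem-kill}(ii), $I_G$ is a $\Cs$-algebra in which the image $e$ of $w^G_{11}$ is a full projection with $eI_Ge=\lC e$. So $I_G$ is isomorphic to an algebra of compact operators.
For $G\ne G'$, the operators $w^G_{ij}dw^{G'}_{kl}$ have finite rank by Lemma \ref{lem-kill}(i), so $I_GI_{G'}=0$.
The preimage $J\subset\lB(H)$ of $\bigoplus_GI_G$ is therefore a type I ideal of $A$, and $A=J+D$.
Since $D$ is simple and not type I, we have $D\cap J=0$. Thus $A$ is a split extension of the exact algebra $D$ by the nuclear algebra $J$, and so it is exact.

Suppose that $N$ is nuclear and $A\subset N\subset\lB(H)$. By Lemma \ref{lem-G}, $N$ contains some $G\in\mathcal G$.
It then contains $T_G$, the $w^G_{ij}$ and $\lK(H)$. By Lemma \ref{lem-kill}(iii), $N$ has a non-exact subalgebra, which is impossible.
\end{proof}

\end{document}
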